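# On the ejection of a planet from nearly circular orbits in systems of three planets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a star with three planets, started arbitrarily close to circular coplanar orbits of any distinct radii, can eject a planet and never come back. The planetary masses are $\mu,\kappa\mu,\eta\kappa\mu$, where $(\kappa,\eta)$ ranges in an open set depending on the neighbourhood considered and $\mu$ is any small enough number. The ejection takes a time $O(1/\mu)$. For four bodies and these mass ratios, this answers Herman's question on wandering domains in the planetary problem. The instability is driven by a mean motion resonance of the two inner planets. The proof uses no numerical computation.

## 1. Introduction

Circular coplanar motions are the reference solutions of planetary theory. Near them, in the approximation of Lagrange and Laplace, the semi-major axes are constant and the eccentricities stay small. KAM theory confirms this picture for many initial data. The circular motions are continued into lower dimensional elliptic tori [2, 11], and maximal tori fill a set of positive measure nearby [1, 6, 9]. Close enough to the circular motions, all semi-major axes are stable for exponentially long times [17]. These results do not say whether a planet can actually leave.

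Herman [14] asked whether the non-wandering set of the $N$-body problem is nowhere dense. He also singled out a local question. Give the star mass one and the planets masses $\mu\tilde m_j$. When $\mu$ is small, are there wandering domains in any neighbourhood of fixed distinct circular orbits, run in one plane and in one direction?

The closest results on instability are those of Clarke, Fejoz and Guardia [7, 8]. They obtain large changes of the elements for widely separated planets with large mutual inclination, and a weak form of Herman's statement for truncated secular systems. Drift along a mean motion resonance has been studied in the restricted problem, with numerical input, in [10, 13]. I know of no published construction of wandering domains near circular motions.

With three planets there are two obstacles. The planar secular system of the two heavier planets is integrable, so it supplies no chaotic forcing. Moreover, averaging breaks down when the third orbit touches the second. We meet the first obstacle by using repeated separatrix crossings as a control. These crossings were studied by Wisdom [19] and Neishtadt [16], and the idea of shadowing prescribed slow paths appears in [5]. The use of two maps to force a drift goes back to [15]. We meet the second obstacle with a summation argument at the scale $\mu^{1/3}$. The ejection itself uses chains of near collisions, as in [3, 4], and a variant of Graf's convex function [12].

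Here is the main result.

**Theorem 1.** *Consider the spatial four-body problem with masses*
$$m_0=1,\qquad m_1=\mu,\qquad m_2=\kappa\mu,\qquad m_3=\eta\kappa\mu .$$
*Assume that*

*(a) $0<a_1<a_2<a_3$ are arbitrary;*

*(b) $\mathcal O$ is a bounded neighbourhood, in the space of heliocentric positions and velocities, of the torus of circular Keplerian motions with these radii, in a given plane and direction.*

*Then there is $\kappa_0>0$ such that each $\kappa_*\in(0,\kappa_0)$ admits constants $\eta_0,C>0$ with the following property. If $|\kappa-\kappa_*|<\eta_0$, $0<\eta<\eta_0$ and $\mu$ is small enough, there are a nonempty open set $\mathcal U\subset\mathcal O$ and a time $T\le C/\mu$ such that every solution starting in $\mathcal U$*

*(i) exists on $[0,T]$, and at time $T$ the outer planet is on a hyperbolic orbit;*

*(ii) lies outside $\mathcal O$, with diameter at least $(t-T)/C$, at every $t\ge T$ at which it exists.*

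*In particular $\mathcal O$ contains a wandering domain.*

The mass ratios stay fixed as $\mu\to0$, as in Herman's question, but they depend on $\mathcal O$. This is unavoidable on the time scale $1/\mu$: for fixed ratios, a small enough neighbourhood is stable for exponentially long times [17]. The theorem does not settle Herman's question for all mass ratios, nor for two planets.

Section 2 describes the limit system and a control which changes the outer eccentricity. Section 3 contains the analytical settings. Section 4 shows that true solutions follow the control, and section 5 deals with the close encounters. The theorem is proved in section 6. Technical proofs are collected in the appendix.

## 2. Formal scheme

Time reversal combined with a reflection preserves the equations and the circular motions. We construct the reversed solution, in the plane. The outer planet arrives from infinity and is captured through encounters with the second planet. It is left on an orbit tangent to that of the second planet, and then descends to a nearly circular orbit. This section treats the descent in the limit $\mu,\eta\to0$.

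### 2.1 Initial settings and choice of the resonance

With heliocentric positions $X_j\in\mathbb C$ and barycentric velocities $v_j$, the Hamiltonian is
$$H=\sum_j m_j\Big(\frac{|v_j|^2}{2}-\frac1{|X_j|}\Big)+\frac12\Big|\sum_j m_jv_j\Big|^2-\sum_{i<j}\frac{m_im_j}{|X_i-X_j|}.$$
Let $a_j,e_j,\varpi_j,\lambda_j$ be the osculating elements of $(X_j,v_j)$. We put
$$L_j=\sqrt{a_j},\quad n_j=L_j^{-3},\quad \Gamma_j=L_j\big(1-\sqrt{1-e_j^2}\big),\quad x_j=\sqrt{\Gamma_j}\,e^{i\varpi_j}.$$
The secular time is $\tau=\mu t$.

For $j=1,2$, let $V_j$ be the average of $1/|X_3-X_j|$ over both longitudes. For an outer ellipse with elements $a,e,\varpi$ we have
$$V_1=V^0(a,e)-e_1b(a,e)\cos(\varpi-\varpi_1)+O(e_1^2).$$
Put $g(a,e)=\partial_\Gamma V^0$ and $\varrho(a,e)=ab/\partial_eV^0$. Then $g$ is the precession rate, and on a level curve of $V_1$
$$ae=\text{const}+e_1\varrho\cos(\varpi-\varpi_1)+O(e_1^2).\tag{1}$$

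**Lemma 1.** *(i) If $a>a_2$ and $a(1-e)\ge a_2$, then $0<g(a,e)<g(a_2,0)$.*

*(ii) If $e_2,e_3>0$ and $a_3(1-e_3)\ge a_2(1+e_2)$, no Fourier coefficient of $V_2$ in $\varpi_3-\varpi_2$ vanishes.*

*(iii) For fixed $a_2<a_3$, we have $\varrho(a_3,1-a_2/a_3)\ne\varrho(a_2,0)$ except for isolated values of $a_1$.*

Consider a resonance $(\ell+q)n_2=\ell n_1$, with coprime $\ell\ge2$ and $q\ge3$. Put $\sigma=(\ell+q)\lambda_2-\ell\lambda_1$ and $z_j=e_je^{i\varpi_j}$. Let $W(\sigma,x_1,x_2)$ be the average of $1/|X_1-X_2|-v_1\cdot v_2$ at fixed $\sigma$.

**Lemma 2.** *The $k$-th harmonic of $W$ is $O(|z|^{kq})$. The first one is*
$$\sum_{j=0}^q(-1)^jC_j\,\bar z_1^{\,j}\bar z_2^{\,q-j}+O(|z|^{q+2}),\qquad C_j>0 .$$
*For all but isolated values of $a_1/a_2$, every nearby resonance of high enough order satisfies $C_1/(qC_0)\neq\varrho(a_2,0)/a_2$.*

Both lemmas are proved in appendix A.1. Moving $a_1$ slightly, we may assume that the inner planets are at such a resonance and that the inequality in lemma 1(iii) holds.

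### 2.2 The two inner planets

Put $c_0=3\big((\ell+q)^2/a_2^2+\kappa\ell^2/a_1^2\big)$ and $\varepsilon=\sqrt{\mu/c_0}$. In the fast time $s=\tau/\varepsilon$ the limit system is
$$\begin{gathered}\sigma'=P,\qquad P'=-\partial_\sigma W,\\ x_1'=i\varepsilon\kappa\,\partial_{\bar x_1}W,\qquad x_2'=i\varepsilon\,\partial_{\bar x_2}W,\qquad x_3'=i\varepsilon\,\partial_{\bar x_3}(V_1+\kappa V_2).\end{gathered}\tag{2}$$
We take $e_2$ close to a small $\delta>0$, and then $e_1>0$ much smaller. By lemma 2, $W$ has one maximum $\sigma_*$ and one minimum per period, both nondegenerate. Thus $(\sigma,P)$ is a pendulum with a saddle at $(\sigma_*,0)$.

Let $F=\max_\sigma W$. For an energy $E\ge F$ put
$$J=\int_0^{2\pi}\!\sqrt{2(E-W)}\,d\sigma,\qquad \mathcal T=\partial_EJ,\qquad S=J|_{E=F}.$$
These functions are invariant under rotations, and $|x_1|^2+\kappa|x_2|^2$ is conserved. In the frame where $x_1>0$, the reduced phase space is therefore the $x_2$-plane. At $\kappa=0$, $x_1$ is constant.

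Fix $E$ so that $\mathcal C=\{F=E\}$ is close to the circle $e_2=\delta$. While the pendulum rests at the saddle, $x_2$ runs along $\mathcal C$ under the flow of $F$, with period $T_0=2\pi/g_2$. Here $g_2$ is close to $g(a_2,0)$.

Let $\psi$ be the time along the flow of $F$, and let $h=E-F$. While the pendulum rotates we have $h>0$, and the averaged equations are
$$\frac{d\psi}{d\tau}=\frac{\partial_hJ}{\mathcal T},\qquad \frac{dh}{d\tau}=-\frac{\partial_\psi J}{\mathcal T}.\tag{3}$$
By (1) and lemma 2, for $\kappa=0$ the restriction of $S$ to $\mathcal C$ is proportional to
$$1+\frac{e_1}{2\delta}\Big(\frac{q\varrho(a_2,0)}{a_2}-\frac{C_1}{C_0}+o(1)\Big)\cos\varpi_2+O(e_1^2),$$
where $o(1)$ refers to $\delta\to0$. So it has a nondegenerate minimum at some $\psi_0$, and this persists for small $\kappa$. At that point $dS=\Lambda\,dF$, with $\Lambda>0$ bounded below as $e_1\to0$.

**Lemma 3.** *For each $\psi_-<\psi_0$ close to $\psi_0$, one orbit of (3) leaves $\mathcal C$ at $\psi_-$ and returns to it, in finite time, at some $\psi_+>\psi_0$. We call it an excursion. The number $\mathfrak n=\int d\tau/\mathcal T$ is strictly decreasing in $\psi_-$. As $\psi_-\to\psi_0$:*

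*(i) $\mathfrak n\to0$ and $(\psi_+-\psi_-)\log\mathfrak n\to0$;*

*(ii) the delay with respect to the motion on $\mathcal C$ is $\mathfrak n(\Lambda+o(1))$;*

*(iii) the two motions stay $O(\mathfrak n)$ apart, and the averaged field of $(x_1/\kappa,x_2)$ differs from its value at the saddle by $O(1/\mathcal T)$.*

The proof is in appendix A.2. An excursion consists of about $\mathfrak n/\varepsilon$ turns of the pendulum.

Fix a base point on $\mathcal C$ away from $\psi_0$. A *letter* $a$ is one loop from the base point to itself, either along $\mathcal C$ (the letter $0$) or with one small excursion. Its duration is $T_a=T_0+c_a$, and the delays $c_a$ fill an interval. A *word* is a finite sequence of letters.

### 2.3 The outer planet

Let $r_j(\theta)$ be the polar equation of the $j$-th ellipse. Define the *gap* $\gamma$ by
$$\frac1{r_2(\theta)}-\frac1{r_3(\theta)}=\gamma+B\big(1-\cos(\theta-\theta_0)\big),\qquad B\ge0 .$$
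The ellipses are nested for $\gamma>0$ and tangent for $\gamma=0$. Near a tangency, complete $\gamma$ to coordinates $(\gamma,Z)$ on the space of pairs of ellipses. We show in section 3.1 that $V_2$ is continuous up to $\gamma=0$, and that
$$|\partial_ZV_2|+|\partial_Z^2V_2|\le C,\qquad |\partial_\gamma V_2|+|\partial_\gamma\partial_ZV_2|\le C\gamma^{-1/2}.\tag{4}$$

**Proposition 1.** *Let $e_*>0$. For small $\delta$, and then small $e_1$, there are $v>0$ and an interval around $a_3$ with the following property. For every outer semi-major axis in this interval and every small $\kappa$, there are a tangent configuration with $x_2\in\mathcal C$ and a word, such that:*

*(i) at this configuration $d\gamma/d\tau\ge v$;*

*(ii) there is a unique limit motion which starts there, follows $\mathcal C$ to the base point and then follows the word;*

*(iii) this motion has $\gamma>0$ for $\tau>0$, and ends with $e_3<e_*$.*

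**Proof.** Let $(I,\theta)$ be action-angle variables of $V_1(\cdot,x_1)$, with frequency $g(I)$. Let $I_0$ be a level on which $e_3$ is close to $e_*/2$.

*The first contact.* Take $\kappa=0$. For $e_1=0$, the minimum of $\gamma$ on the torus $\{I=\text{const}\}\times\mathcal C$ is attained on the circle $\varpi_3-\varpi_2=\pi$. It is transversally nondegenerate and equals
$$\frac1{a_2(1+e_2)}-\frac1{a_3(1-e_3)}.$$
For $e_1>0$, formula (1) adds a multiple of $e_1\cos\varpi_3$. Near the level where the minimum vanishes, its coefficient is nonzero by lemma 1(iii), if $\delta$ is small.

Hence there is a level $I^*$ such that $\gamma>0$ on the tori with $I<I^*$. On the torus $I=I^*$, $\gamma$ has exactly one zero, which is a nondegenerate minimum. We choose the base point away from this contact. For $I\le I^*$ we also have $\gamma>0$ when $x_2$ lies slightly inside $\mathcal C$, as it does during an excursion. By lemma 1(i), $g/g_2$ stays in a compact subset of $(0,1)$ for $I_0\le I\le I^*$.

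Call a letter *admissible* at $(I,\theta)$ if $\gamma>0$ along it. Below $I^*$ every letter is admissible. At $I^*$ there are two phases $\theta_-$ and $\theta_+=\theta_-+gT_0$, distinct modulo $2\pi$, such that a letter is admissible provided it neither starts at $\theta_-$ nor ends at $\theta_+$.

*The gain of a letter.* For small $\kappa$, an admissible letter maps $(I,\theta)$ to
$$\big(I+\kappa\Psi_a(I,\theta)+o(\kappa),\ \theta+gT_a+o(1)\big),$$
where
$$\Psi_a=\int_0^{T_a}\Big[-\partial_\theta V_2\big(I,\theta+g\tau;x_2^a(\tau)\big)+\partial_{x_1}I(I,\theta+g\tau)\cdot y^a(\tau)\Big]d\tau .$$
Here $y^a$ is the limit of $\kappa^{-1}dx_1/d\tau$. Both terms have zero mean in $\theta$, the second because $I$ is an action. They are bounded even at $I^*$, by (4) and the inequality $|\partial_\theta\gamma|\le C\sqrt\gamma$ for a nonnegative function.

We claim that, for each $I\in[I_0,I^*]$, no bounded measurable function $u$ satisfies
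$$\Psi_a(\theta)=u(\theta)-u(\theta+gT_a)\quad\text{a.e., for every letter }a.\tag{5}$$
Choose $k\in\{2,3\}$ so that $\zeta=e^{ikgT_0}$ is bounded away from $1$. Let $\hat\Psi_a$ be the $k$-th Fourier coefficient of $\Psi_a$. If (5) holds, then $\hat\Psi_a(1-\zeta)=\hat\Psi_0(1-\zeta e^{ikgc_a})$. The limit $\hat\Psi'$ of $(\hat\Psi_a-\hat\Psi_0)/c_a$, computed below, then satisfies
$$\hat\Psi'(1-\zeta)+ikg\zeta\hat\Psi_0=0.\tag{6}$$

At $x_1=0$ the function $\partial_{x_1}I$ is a pure first harmonic, by rotational symmetry. By lemma 3, the second term of $\Psi_a$ therefore contributes $O(e_1)$ to $\hat\Psi_0$ and to the difference quotients.

Let $A(x_2)$ be the $k$-th coefficient of $V_2$. The gap grows quadratically in $\theta$ away from its minimum. So (4) gives $A$ the modulus of continuity $Cd\log(1/d)$ on and inside $\mathcal C$. By lemma 3, up to an error $o(c_a)$, we may replace the excursion by a pause of length $c_a$ at the time $\tau_0$ when $\psi=\psi_0$. The first term thus contributes
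$$-ik\int_0^{T_0}Ae^{ikg\tau}d\tau\quad\text{to }\hat\Psi_0,\qquad -ik\Big[A(\tau_0)e^{ikg\tau_0}+ikg\int_{\tau_0}^{T_0}Ae^{ikg\tau}d\tau\Big]\quad\text{to }\hat\Psi'.$$
As $e_1\to0$, $A(\tau)$ tends uniformly to $A_ke^{-ikg_2\tau}$, where $A_k\ne0$ by lemma 1(ii). The left side of (6) then tends to
$$ikA_k(1-\zeta)\,e^{ik(g-g_2)\tau_0}\,\frac{g_2}{g-g_2},$$
which is bounded away from zero. This proves the claim for small $e_1$.

*Words with negative gain.* Fix an open arc $\mathcal A$ whose closure avoids $\theta_\pm$. For given $I$ and $\theta\ne\theta_\pm$, let $u(\theta)$ be the infimum of $\sum\Psi_a$ over admissible words leading from $\theta$ into $\mathcal A$, at $\kappa=0$. This function is upper semicontinuous.

Since the delays fill an interval, any phase other than $\theta_-$ can be joined exactly to any phase other than $\theta_+$ by an admissible word of bounded length. Hence $u$ is either bounded or identically $-\infty$. If it is bounded, then $u(\theta)\le\Psi_a(\theta)+u(\theta+gT_a)$ for almost every $\theta$. Integration gives (5), which is impossible. So $u\equiv-\infty$.

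By compactness there are $I^\dagger>I^*$ and finitely many words with the following property. From every point of $[I_0,I^\dagger]\times\overline{\mathcal A}$, one of them is admissible, ends in $\mathcal A$, and has gain at most $-1$. For small $\kappa$ that word lowers $I$ by at least $\kappa/2$. Finitely many repetitions bring $I$ below $I_0$.

*The starting point.* At the level $I^*$, the motion issuing from the contact reaches the base point at the phase $\theta_+\neq\theta_-$. An admissible word takes it from there into $\mathcal A$.

At a level slightly above $I^*$, the set $\{\gamma<0\}$ is a small disc. Start at a boundary point where the flow leaves the disc transversally, and call the rate $2v$. Then $\gamma$ stays positive until that same word has been completed. All these properties persist under small changes of $a_3$.

For small $\kappa>0$, (4) shows that the bracket of $\gamma$ with $V_2$ is bounded, so $d\gamma/d\tau\ge v$ near the starting point. With $\gamma$ as independent variable, the equations for $Z$ have an integrable Lipschitz constant $O(\gamma^{-1/2})$. The motion from the tangency is therefore unique, and it is $O(\kappa)$-close to that for $\kappa=0$. ∎

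We now choose $a_3$, in the interval of proposition 1, so that $n_2/n_3=M/N$ is a reduced fraction with $N$ large. How large depends only on $v$ and the earlier choices. We define the *detuning* and its scale by
$$\Delta=2\pi\Big(N\frac{n_2}{n_3}-M\Big),\qquad \nu=\mu^{1/3}.$$

## 3. Analytical settings

### 3.1 The interaction near a tangency

Consider Keplerian motions of planets 2 and 3 close to the tangent configuration, and one passage of planet 3 through the direction $\theta_0$. Let $\varphi$ be the mean longitude of planet 2 at that instant, counted from the direction $\theta_0$.

The two angular velocities differ at the contact point. So for $|\varphi|\le\varphi_1$, with $\varphi_1\ll1/N$, there is one conjunction nearby, at a time $t_c$. At this conjunction $1/r_2-1/r_3$ equals
$$D=\gamma+\beta\varphi^2,$$
with $\beta>0$ smooth.

Let $\xi=X_3-X_2$ and $\Omega=\chi/|\xi|$. Here $\chi(X_2,X_3)$ is a smooth cutoff, equal to $1$ near the contact point. Let $U=\int\Omega\,dt$ over the passage. We take the support of $\chi$ so small that $U=0$ for $|\varphi|\ge\varphi_1/2$.

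**Lemma 4.** *For $D>0$ we have $|\xi|\asymp D+|t-t_c|$ and $U=\tilde U(D,\varphi,\gamma,Z)$. A derivative of $\tilde U$ is $O(D^{-i})$ if it is of order $i\ge1$ in $D$, and $O(|\log D|)$ otherwise. In particular, where $\varphi^2\le CD$,*
$$|U|+|\partial_ZU|\le C|\log D|,\qquad |\partial_\varphi U|\le CD^{-1/2},\qquad |\partial_\varphi^2U|+|\partial_\gamma U|\le C/D.\tag{7}$$

**Proof.** Use the difference $y$ of the polar angles as integration variable. Then $\xi=y\,\mathbf a+D\,\mathbf b$, with $\mathbf a,\mathbf b$ smooth and linearly independent. Differentiate under the integral sign. ∎

Up to a smooth term, $V_2$ is the integral of $U$ in $\varphi$ against a smooth weight. Integrating the bounds of lemma 4 gives its continuity and (4).

### 3.2 Normal form away from the tangency

We use the averaging lemma of [18], with additional slow canonical variables as in [2], in the following form.

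**Lemma 5.** *Let $H_0(I)+f(I,\lambda,x)$ be analytic, with $|f|\le\mu$, on the complex $r$-neighbourhood of a set of actions, $r\le 1$, and on fixed complex neighbourhoods in $\lambda$ and $x$. Suppose that $|k\cdot\partial H_0|\ge\alpha$ there for all $|k|\le K$ outside a lattice $\mathcal L$, and that $\mu K\le c\alpha r$.*

*Then a canonical transformation, defined on proportionally smaller neighbourhoods, turns the Hamiltonian into $H_0+f_{\mathcal L}+f'+f''$. Here $f_{\mathcal L}$ is the part of $f$ with harmonics in $\mathcal L$, the term $f'$ has only such harmonics, and*
$$|f'|\le C\mu^2K/(\alpha r),\qquad |f''|\le C\mu e^{-cK}.$$
*The transformation moves $I$ by $O(\mu K/\alpha)$ and the other variables by $O(\mu K/(\alpha r))$.*

Apply it to $H/\mu$ on a compact set where $\gamma>0$, for actions with $\Delta\asymp\nu$ and $(\ell+q)n_2-\ell n_1=O(\varepsilon)$. Take $K=\mu^{-1/100}$, $\alpha=c\nu$ and $r=\mu^{2/5}$, with $\mathcal L$ generated by $\sigma$. The actions move by $o(\varepsilon)$ and the other variables by $o(1)$.

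The two actions that commute with $\sigma$ are then constant up to exponentially small errors. Rescaling the third, we obtain
$$\sigma'=\partial_P\mathcal K+O(\varepsilon^3),\qquad P'=-\partial_\sigma\mathcal K+O(\varepsilon^3),\qquad x'=\varepsilon Y+O(\varepsilon^3).\tag{8}$$
Here $x=(x_1,x_2,x_3)$, and $Y$ is the Hamiltonian field of $\mathcal K$ in $x$. As $\mu\to0$ and then $\eta\to0$, $\mathcal K$ tends to $P^2/2+W$ and $Y$ tends to the field in (2), with all derivatives.

From now on we work along sequences $\kappa\to\kappa_*$, $\eta\to0$, $\mu\to0$, with $\mu$ so small compared with $\eta$ that this convergence holds. The symbol $o(1)$ refers to such sequences.

## 4. Quantitative study of the descent

Let $h$ be $\mathcal K$ minus its value at the saddle for the current $x$. A *box* is a region where $\sigma$, lifted to $\mathbb R$, is within a small $\rho$ of one of the saddles.

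A continuous path of solutions is *ready* if two conditions hold:

- each solution lies in one and the same box, with $h=O(\varepsilon)$, at a time depending continuously on the solution;
- the two end solutions leave that box by opposite sides, within a secular time $o(1)$.

### 4.1 Leaving the tangency

Take the tangent configuration of proposition 1 and Keplerian motions with $\varphi=0$. Put $t=0$ a short fixed time after the conjunction, when the planets have left the support of $\chi$. Set $\sigma=\sigma_*$ and $\Delta=\nu$. Two parameters remain free, and form the square
$$\mathcal Q=\big\{\,|\gamma(0)|\le\kappa\nu^2,\ \ |P(0)|\le1\,\big\},\qquad P=\frac{(\ell+q)n_2-\ell n_1}{\sqrt{c_0\mu}} .$$

**Proposition 2.** *If $N$ is large, $\tau_1$ is small and then $\kappa_*$ is small, the following holds for every small $\rho$. Each path in $\mathcal Q$ joining the sides $P(0)=\pm1$ contains a subpath whose solutions exist for $0\le\tau\le\tau_1$. They satisfy $\Delta\asymp\nu$, their slow variables converge to the limit motion of proposition 1, and the subpath is ready at $\tau_1$.*

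**Proof.** Put $m=m_2=\kappa\nu^3$. The constants $c,C$ do not depend on $\tau_1,\kappa,\eta,\mu$.

A *visit* is a passage with $|\varphi|\le\varphi_1$. While $\Delta\asymp\nu$, visits come in *runs*. Within a run they are $N$ revolutions apart, and $\varphi$ increases by about $\Delta$ each time. The first run starts at $\varphi\approx\nu$, and later runs go from $-\varphi_1$ to $\varphi_1$. Consecutive runs are separated by times of order $1/\nu$.

A subscript $i$ denotes the osculating value at the conjunction of the $i$-th visit, except that $\Delta_i$ is taken just after that visit.

We argue by continuity. For a small fixed $\iota$, assume that up to the time $t\le\tau_1/\mu$:

- $\nu/2\le\Delta\le2\nu$, and within a run $\varphi$ advances by between $\nu/3$ and $3\nu$;
- the slow variables are within $\iota$ of their initial values;
- $|\sigma-\sigma_*|\le C\rho$, and $|P|\le C\rho$ between visits;
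- $\gamma\ge v\mu t/4-\iota(\nu^2+\varphi^2)$ during visits.

In the first run $\varphi\ge\nu/3$, and in later runs $\mu t\ge c\nu^2$. Hence
$$D\ge c(\nu^2+\varphi^2+\mu t).\tag{9}$$
Moreover $D\asymp D_i$ on the segment joining the data of two consecutive visits. We shall recover all the assumptions with room to spare.

*One visit.* During a visit the elements and $\varphi$ vary by $O(\mu+m/D)=O(\kappa\nu)$. The gap varies less. Indeed, a change of velocity of a planet at the angle $\theta$ leaves $r(\theta)$ fixed, so it changes $\gamma$ by a relative amount $O(|\theta-\theta_0|)$. Since $|\theta-\theta_0|\le C(\sqrt D+|t-t_c|)$, the gap varies by $O(\mu+mD^{-1/2})$. Thus $D$ varies by a relative amount $O(\kappa)$, and
$$\varphi_{i+1}-\varphi_i=\Delta_i+O(\mu+m/D_i).\tag{10}$$
By (9), the $k$-th run has $\sum m/D_i\le C\kappa\nu/\sqrt k$. So on any interval of length $t$,
$$\sum m/D_i\le C\kappa(\nu+\sqrt{\mu t}).\tag{11}$$
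The total variation of the slow variables, and the integrals $\int|\dot\lambda_j-n_j|\,dt$, are therefore at most
$$\mathcal V(t)=C\big(\mu t+\kappa(\nu+\sqrt{\mu t})\big).$$

*The singular part.* Let $y$ be $L_2$, $L_3$ or $\gamma$. The term $\Omega$ contributes $m[y,\Omega]$ to $\dot y$, where $[\cdot,\cdot]$ is the Poisson bracket of planet 3 plus $\eta$ times that of planet 2.

Compare a visit with the Keplerian motion that osculates at its conjunction. The velocities differ by $O(\mu+m/D)$ and the positions by $O((\mu+m/D)|t-t_c|)$. The visit therefore contributes
$$m[y,U]_i+O\big(m(\mu+m/D_i)/D_i\big)=m[y,U]_i+O(m\nu/D_i).$$
For $y=L_j$ we have $[y,U]=p\,\partial_\varphi U$, with $p$ a smooth function of the slow variables. For $y=\gamma$ the same holds up to $O(|\log D|)$, because $[\gamma,\gamma]=0$. In particular $|\Delta_{i+1}-\Delta_i|\le C(\mu+mD_i^{-1/2})$.

From (7), (9), (10) and $\mu=\nu^3$ we get
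$$U_{i+1}-U_i=\Delta_i(\partial_\varphi U)_i+O(\nu^2/D_i).$$
Sum by parts. The variation of $p/\Delta$ costs a further $O(m\nu/D_i)$ per visit, and $U$ vanishes between runs. Hence, up to the visit $j$,
$$\sum_{i\le j} mp_i(\partial_\varphi U)_i=m\Big(\frac{p_jU_j}{\Delta_j}-\frac{p_1U_1}{\Delta_1}\Big)+O\Big(\nu\sum_{i\le j}\frac m{D_i}\Big).\tag{12}$$
The same formula holds between any two visits.

*The regular part.* The remaining perturbation is smooth, and each of its terms involves at most two longitudes. Expand it in Fourier series. The harmonics of order above $\mu^{-1/100}$ are negligible.

A harmonic that is not resonant at $\Delta=P=0$ has frequency at least $c$. Integration by parts shows that these harmonics contribute $O(\mu)$ in total. A resonant harmonic that involves $\lambda_3$ has frequency at least $c\nu$. These contribute
$$O\big(\mu/\nu+\mu\mathcal V/\nu^2\big)=O(\nu^2+\nu\mathcal V).$$

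*The detuning.* By (11) and (12), the interactions with planet 3 change each $L_j$, over an interval of length $t$, by
$$O\big(\nu^2|\log\nu|+\nu\mathcal V(t)\big).\tag{13}$$
This holds between visits; during a visit there is an additional $O(\kappa\nu)$. The resonant term $W$ does not change $(\ell+q)L_1+\kappa\ell L_2$, and $P$ is bounded. Therefore
$$|\Delta_j-\Delta_1|\le C\nu\big(\nu^{1/2}+\sqrt{\mu t}\big).\tag{14}$$
For small $\tau_1$ and $\kappa$, this recovers the first two assumptions.

*The gap.* Consider first the regular part of $\dot\gamma/\mu$. Its mean and its harmonics in $\sigma$ add up to the rate in proposition 1, up to $O(\rho+\tau_1+\kappa)$. The resonant harmonics of the pair (1,3) add up to less than $v/10$, since the interaction of this pair is analytic and $N$ is large. Those of the pair (2,3) are $O(\kappa)$. So the regular part increases $\gamma$ by at least $v\mu t/2-C\mu$.

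In the singular part, the logarithmic terms add up to $O(m/\nu)$ per run. Together with the error in (12), they give $O(\kappa(\nu^2+\mu t))$.

The two boundary terms in (12) are each as large as $\kappa\nu^2|\log\nu|$, but they nearly cancel. By lemma 4, (14) and $D_1\asymp\nu^2$, their difference is at most
$$C\kappa\nu^2\Big(\Big|\log\frac{D_j}{D_1}\Big|+\big(\nu^{1/2}+|\varphi_j|+\sqrt{\mu t}\big)|\log\nu|\Big)\le C\kappa D_j .$$
Since $D_j=\gamma_j+\beta\varphi_j^2$, we conclude that
$$\gamma_j\ge v\mu t/3-C\kappa(\nu^2+\varphi_j^2).$$
For $\kappa\ll\iota$ this recovers the fourth assumption, up to and including the next visit.

*The pendulum.* On an interval of bounded fast time we have $\mathcal V=O(\mu^{1/4})$, so (13) is $o(\varepsilon)$. On such an interval, $\sigma$ therefore follows the frozen pendulum up to $o(1)$.

Let $y_k$ be the value of $\sigma-\sigma_*$ at the fast time $k$. Near the saddle,
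$$y_{k+1}=2\cosh\omega\cdot y_k-y_{k-1}+O(\rho^2)+o(1),\qquad \omega\ge c .$$
Suppose that $|y_j|\le\rho$ for $j\le k$ along a path, and that $y_k=\pm\rho$ at its ends. Then $\pm y_{k+1}>\rho$ at the ends, so some subpath has the same property for $k+1$. The induction starts from $y_0=0$, by varying $P(0)$. This selection maintains the third assumption up to $\tau_1$.

*Convergence.* By the bound $\mathcal V$, every limit of the slow variables is continuous and starts at the tangency. It has $\gamma\ge v\tau/4$. For $\tau>0$ the normal form (8) applies, and lemma 6(d) below shows that the limit follows the saddle flow. By the uniqueness in proposition 1, it is the limit motion. Running the selection with $\rho/C$ in place of $\rho$ gives a ready path, again by lemma 6(d). ∎

### 4.2 Following a word

Let $h_j$ be the value of $h$ when a solution enters the $j$-th box from the left. Write $S'=dS/d\psi$ on $\mathcal C$, evaluated at the current phase.

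**Lemma 6.** *Given $\iota>0$, for small $\rho$ and then small $h_*$, the solutions of (8) near $\mathcal C$ have the following properties.*

*(a) If $\iota\varepsilon\le h_j\le h_*$, the solution enters the next box after a fast time $O(|\log h_j|)$, and $|h_{j+1}-h_j+\varepsilon S'|\le\iota\varepsilon$.*

*(b) If $-C\varepsilon\le h_j\le-\iota\varepsilon$, it leaves the box on the left after a fast time $O(|\log\varepsilon|)$.*

*(c) If it stays in the box longer than $C|\log\varepsilon|$ and leaves on the right, then $|h_{j+1}+\varepsilon S'|\le\iota\varepsilon$.*

*(d) During such a long stay, of bounded secular duration, $h=O(\varepsilon)$ and $x$ follows the saddle flow up to $o(1)$. Exits with $h=O(\varepsilon)$ are transversal.*

The proof is in appendix A.2.

**Proposition 3.** *The ready path of proposition 2 contains a solution that follows the motion of proposition 1 to its end, with any prescribed accuracy.*

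**Proof.** There are finitely many excursions. It suffices to show that a ready path close to the planned motion before an excursion contains a ready path close to the end of that excursion.

Fix a small window of phases around $\psi_-$. The solutions that leave the box on the right form an open set, and so do those that leave on the left. Exit times are continuous. Moving from the end that leaves on the right, we therefore meet every exit time up to any given bound. So there is a subpath whose solutions leave on the right, with phases running over the window from one end to the other.

At $\psi_-$ we have $S'<0$. By lemma 6(c) and (a), $h$ grows by at least $c\varepsilon$ per turn until it reaches $h_*$. This takes $O(h_*/\varepsilon)$ turns and a secular time $O(h_*|\log h_*|)$. For $h\ge h_*$, the one-frequency averaging theorem gives (3). The final descent from $h_*$ is estimated like the initial rise.

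Thus the solutions follow the corresponding excursions, and $\varepsilon$ times their number of turns approximates $\mathfrak n$. The errors vanish with $h_*$. By lemma 3, the numbers of turns at the two ends of the subpath differ by at least $c/\varepsilon$.

Let $A=S'(\psi_+)>0$. With $\iota$ and the window small, each turn of the final descent lowers $h$ by between $0.8A\varepsilon$ and $1.2A\varepsilon$. Let $j$ be the last index with $h_j>2A\varepsilon$ for the end solution that makes more turns.

The solutions with $h_i>\iota\varepsilon$ for $1\le i\le j$ form an open set which contains this end and not the other. On the component containing this end, $h_j$ is continuous. It tends to $\iota\varepsilon$ at the boundary of the component, because an earlier index reaching that value would make the next $h_i$ negative.

Choose a subpath on which $h_j$ runs from $1.5A\varepsilon$ to $0.5A\varepsilon$. On it $h_{j+1}=O(\varepsilon)$. At one end $h_{j+1}\ge0.3A\varepsilon$, and at the other $h_{j+1}\le-0.3A\varepsilon$. By lemma 6(a) and (b), this subpath is ready.

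After the last excursion, take a solution that stays in its box until the final time. ∎

## 5. Geometry of the close encounters

We now follow the solutions of $\mathcal Q$ into the past, and reverse time to describe them. Use units with $a_2=1$. In the limit, planet 2 moves on a fixed ellipse of eccentricity close to $\delta$. Planet 3 overtakes it tangentially, with a relative speed $u$ bounded below by a constant $u_0$ depending only on the radii.

A *chain* is a finite sequence of Keplerian arcs of planet 3, each running from one collision with planet 2 to the next. At each collision the relative speed is preserved, and the outgoing relative velocity differs from plus or minus the incoming one.

Let $\vartheta$ be the angle between the outgoing relative velocity and $v_2$, at a collision point $X$. For small $\vartheta\ne0$, the new conic meets the ellipse at exactly one other point $X'$. Its angular distance from $X$ is $\Theta(\vartheta)$, with $\Theta'(0)\ne0$. There is $\Theta_0>0$, depending only on the radii, such that for $|\Theta|\le3\Theta_0$ and $u_0/2\le u\le1/2$ the conic stays away from planet 1.

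If $|v_2|+u>\sqrt{2/|X|}$, a small $\vartheta$ gives a hyperbola, and we choose its sign so that $X'$ lies in the past. This ends the chain. Otherwise every $\vartheta\neq0$ gives an ellipse, and we use the next lemma.

**Lemma 7.** *For a dense set of small $\vartheta$, the next collision takes place at $X'$, and the difference of the two arrival times at $X'$ has a simple zero there as a function of $\vartheta$.*

Let $G_j$ be the angular momenta per unit mass and $\mathbf e_j$ the eccentricity vectors. Each velocity is $(X/|X|+\mathbf e_j)/G_j$ turned through a right angle, and $\mathbf e_j\cdot X/|X|=G_j^2/|X|-1$. It follows that the relative speeds at $X$ and $X'$ satisfy
$$u'^2-u^2=Q\Big(\frac1{|X|}-\frac1{|X'|}\Big),\qquad Q=\frac{2(G_3-G_2)^2}{G_2G_3}.$$
For $e_2=0$ we have $G_3=1+u\cos\vartheta$. So $Q=Q_0(\Theta,u)+O(e_2)$, where $Q_0$ is even in $\Theta$ and strictly decreasing in $|\Theta|$.

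A bounded number of steps brings the collision point near the true anomaly $\pi/2-\Theta_0$, and changes $u$ by $O(e_2)$. Then go repeatedly round the triangle of true anomalies $\pi/2-\Theta_0$, $\pi/2$, $\pi/2+\Theta_0$, with arbitrary accuracy. Each round increases $u^2$ by
$$2e_2\sin\Theta_0\,\big(Q_0(\Theta_0,u)-Q_0(2\Theta_0,u)\big)+O(e_2^2)\ge ce_2 ,$$
if $\delta$ is small. Since $u=1/2$ allows a hyperbola, the chain ends after finitely many steps.

**Lemma 8.** *Consider a path of solutions close to an incoming arc of a chain. Suppose that its end solutions pass planet 2 on opposite sides, at distances much larger than $\mu$. Take a closed interval of outgoing directions that avoids plus or minus the incoming one. Then some subpath keeps $|\xi|\ge c\mu$ and leaves with directions running over that interval. The errors tend to zero with the distance to the incoming arc.*

**Lemma 9.** *Consider four bodies of total mass at most $2$, and let $w_i$ be their inertial coordinates along some axis. There is an absolute constant $\epsilon_0>0$ with the following property. Suppose that at some instant*
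$$\dot w_3=V>0,\qquad w_3=R>\frac1{\epsilon_0^4V^2},\qquad |w_i|<\epsilon_0R\quad(i\ne3).$$
*Then, a time $t\ge0$ later, $\max_iw_i\ge\epsilon_0(R+Vt)$, as long as the solution exists.*

Lemmas 7–9 are proved in appendix A.3. The independence of $\epsilon_0$ from the mass ratios is essential here.

**Proposition 4.** *There are $T',c>0$ such that every path in $\mathcal Q$ joining the sides $\gamma(0)=\pm\kappa\nu^2$ contains a point with the following properties. Its reversed solution keeps all mutual distances at least $c\mu$ on $[0,T']$. At time $T'$ it satisfies the hypotheses of lemma 9, with a fixed margin and with $R$ as large as we wish.*

**Proof.** The Keplerian motions at the ends of the path pass on opposite sides, at a distance of order $\kappa\nu^2$. The perturbation displaces them by $O(\mu|\log\mu|)$ before the conjunction. So lemma 8 applies at the first collision.

Use a small interval of directions around the one prescribed by the chain. By lemma 7 and the transversality of the conics at $X'$, the ends of the resulting subpath pass on opposite sides at the next collision. We may thus iterate, choosing the intervals backwards from the last one. Planet 2 recoils by $O(\eta)=o(1)$, and planet 1 contributes $O(\mu)$.

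Finally, follow the hyperbola to a large fixed distance, and take the axis along its asymptote. ∎

## 6. Proof of theorem 1

Choose $e_*$ and $\delta$ small and the semi-major axes close to the given ones, so that the descent ends in the interior of $\mathcal O$. Make the choices of sections 2 and 4.1; they determine $\kappa_0$.

Suppose that the theorem fails at some $\kappa_*$. Then it fails, with constants $C\to\infty$, along a sequence $\kappa\to\kappa_*$, $\eta\to0$, $\mu\to0$ of the kind considered in section 3.2.

Let $\mathcal B\subset\mathcal Q$ be the set of data whose future reaches the interior of $\mathcal O$ within the time $C/\mu$, with $C$ given by the length of the word. By propositions 2 and 3, $\mathcal B$ meets every path joining the sides $P(0)=\pm1$.

Let $\mathcal E'$ be the closed set of data described in proposition 4. It lies in the open set $\mathcal E$ of data whose reversed solution exists up to $T'$ and satisfies the hypotheses of lemma 9 there. Every path joining the other two sides meets $\mathcal E'$. By the crossing property of the square, $\mathcal E'$ contains a continuum joining the sides $P(0)=\pm1$. Hence $\mathcal E$ contains a path joining them, and $\mathcal E\cap\mathcal B\ne\emptyset$.

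Reverse a solution in this intersection. It starts in the interior of $\mathcal O$, and at a time $T\le C/\mu+T'$ it satisfies the hypotheses of lemma 9, with planet 3 on a hyperbola. These conditions are open in the spatial problem, so they hold on a neighbourhood $\mathcal U$ of the initial point.

Lemma 9 now gives (ii), once $\epsilon_0R$ exceeds the size of the configurations in $\mathcal O$. This is a contradiction, and (i) and (ii) are proved. No orbit from $\mathcal U$ is periodic, so a smaller open subset is disjoint from all its images at times $t\ge1$. ∎

## A. Technicalities

### A.1 Coefficients of the disturbing function

Let $c_k=4^{-k}\binom{2k}{k}$. For $|X|<|X'|$,
$$\frac1{|X-X'|}=\frac1{|X'|}\sum_{i,k\ge0}c_ic_k\Big(\frac X{X'}\Big)^k\Big(\frac{\bar X}{\bar X'}\Big)^i.\tag{15}$$
On an ellipse with true anomaly $f$ and angular momentum $G$,
$$\langle r^{-n-1}\cos kf\rangle=L^{-3}G^{1-2n}\frac1{2\pi}\int_0^{2\pi}(1+e\cos f)^{n-1}\cos kf\,df.\tag{16}$$

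**Proof of lemma 1.** (i) Up to a constant, $V^0$ is a positive combination of the terms $L^{-3}G^{1-2n}P_n(e)$, with $n\ge2$ even and $P_n$ the mean of $(1+e\cos f)^{n-1}$. Since $\partial_\Gamma=-\partial_G$, such a term contributes
$$L^{-3}G^{-2n}\big[(2n-1)P_n+(1-e^2)P_n'/e\big]>0$$
to $g$. Integration by parts gives $P_n'/e\le\frac12(n-1)(n-2)(1+e)^{n-3}$. The bracket is therefore at most $\frac12n(n+1)(1+e)^{n-1}$, with equality at $e=0$. Since $G^2\ge a_2(1+e)$ and $L^2>a_2$, the claim follows.

(ii) For planet 3, (16) is nonnegative, and positive for $n>k$. For planet 2, $\langle r^n\cos kf\rangle$ is a positive multiple of $\int(1+e\cos f)^{-n-2}\cos kf\,df$, which has the sign $(-1)^k$. So all the terms of (15) have the same sign. The tangent case follows by continuity and monotone convergence.

(iii) We have $\langle r_1^n\cos f_1\rangle=-\frac12(n+2)a_1^ne_1+O(e_1^3)$. The terms with $n\le5$ give
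$$\varrho=\frac54a_1\Big[1-\frac{1+3e^2/4}{8}\,\frac{a_1^2}{a^2(1-e^2)^2}+O(a_1^4)\Big].$$
If $a(1-e)=a_2$, the second term carries the factor $(1+3e^2/4)/(1+e)^2$, which is less than $1$ for $e>0$. The two analytic functions of $a_1$ are therefore different. ∎

**Proof of lemma 2.** The orders of the harmonics are given by the d'Alembert rules. The term $v_1\cdot v_2$ enters the first harmonic at order $2\ell+q-2\ge q+2$.

The lowest terms are obtained by setting $z_j=0$ and keeping $\bar z_j$. With the eccentric longitude $\phi$ and $\zeta=\bar ze^{i\phi}/2$, Kepler's formulas become
$$X=ae^{i\phi},\quad \bar X=ae^{-i\phi}(1-\zeta)^2,\quad e^{i\lambda}=e^{i\phi-\zeta},\quad d\lambda=(1-\zeta)\,d\phi .$$
Insert these in (15) and put $\alpha=a_1/a_2$. We obtain
$$C_j=\frac1{2^qa_2}\sum_{k\ge0}c_kc_i\,\alpha^{k+i}A_j(i)\,B_{q-j}(i),\qquad i=k+\ell+j .$$
Here $A_j(i)$ and $B_j(i)$ are the coefficients of $\zeta^j$ in $(1+\zeta)^{2i+1}e^{\ell\zeta}$ and in $(1-\zeta)^{-2i}e^{(\ell+q)\zeta}$, respectively. So $C_j>0$.

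Let $\ell\to\infty$, with $\alpha^{3/2}=\ell/(\ell+q)$ converging in $(0,1)$. Define $y\in(\alpha,1)$ by $\alpha^{-3/2}y^2+y=2$, and put $\zeta=1-y$. Then $B_j(i)\,\zeta^jy^{2i}e^{-(\ell+q)\zeta}$ is the probability that a Poisson variable plus an independent negative binomial variable equals $j$. For $i=\ell$ the mean of this sum is $q$.

All these probabilities are $O(\ell^{-1/2})$. By the local limit theorem, those with $i-\ell$ fixed and $j\in\{q-1,q\}$ are asymptotically equal, and of exact order $\ell^{-1/2}$. The normalized series for $C_0$ and $C_1$ are therefore dominated by $C\sum(k+1)(\alpha/y)^{2k}$. Comparing them term by term,
$$\frac{C_1}{qC_0}\sim\frac{3\ell\alpha\zeta}{qy^2}=\frac{3\alpha}{2+y}.$$
This analytic function of $\alpha$ behaves like $3\alpha/2$ near $0$, whereas $\varrho(a_2,0)/a_2$ behaves like $5\alpha/4$. So they agree only at isolated points. ∎

### A.2 The pendulum

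**Proof of lemma 3.** Write $F-W=y^2w(y,\psi,h)$ for $|y|\le\pi$, with $y=\sigma-\sigma_*$ and $w>0$ smooth. Then $J=\int\sqrt{2(h+y^2w)}\,dy$. As $h\to0$, differentiation under the integral sign gives
$$\mathcal T\asymp|\log h|,\qquad \mathcal T-\partial_hJ\to-\partial_hS,\qquad \partial_\psi J\to S',\qquad \partial_h^2J\to-\infty .$$
At $\psi_0$ we have $-\partial_hS=\Lambda$.

The level curve $J=S(\psi_-)$ is thus a graph over the interval where $S<S(\psi_-)$. It is traversed with $d\psi/d\tau=1+o(1)$. Along it
$$\mathfrak n=\int\frac{d\psi}{\partial_hJ},\qquad c_a=\int(\mathcal T-\partial_hJ)\frac{d\psi}{\partial_hJ}.$$
Larger excursions have larger $h$, and hence smaller $\partial_hJ$. This gives the monotonicity of $\mathfrak n$, and (ii).

On the middle half of the interval we have $h\ge(\psi_+-\psi_-)^3$, which gives (i). The field of the slow variables differs from its value at the saddle by $O(|y|)$, so its average differs by $O(1/\mathcal T)$. This gives (iii). ∎

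**Proof of lemma 6.** Let $d$ be the distance to the saddle, and $F$ the saddle value of $\mathcal K$. Since $d_x\mathcal K\cdot Y=0$, we have
$$h'=-\varepsilon\,dF\cdot Y+O(\varepsilon^3)=O(\varepsilon d+\varepsilon^3).$$
During a stay $[s_1,s_2]$ in a box, the exponential dichotomy at the saddle gives
$$d(s)\le C\big(\varepsilon+\rho e^{-c(s-s_1)}+\rho e^{-c(s_2-s)}\big).$$
Integrating this bound gives the first part of (d). It also shows that $h$ changes by $O(\rho\varepsilon)$ in a time $O(|\log\varepsilon|)$.

In a stay longer than $C|\log\varepsilon|$, the solution comes within $O(\varepsilon)$ of the saddle, where $h=O(\varepsilon^2)$. This happens within a logarithmic time of both ends of the stay. Hence $h=O(\rho\varepsilon)$ at entry and at exit. At the boundary of the box $|P|\ge c\rho$, so exits are transversal.

If $|h_j|\ge\iota\varepsilon$ and $\rho\ll\iota$, the stay is therefore short and $h$ keeps its sign. For $h<0$ the solution is reflected. For $h>0$ it passes, with $\sigma'\ge c\sqrt{h+(\sigma-\sigma_*)^2}$, which bounds the time.

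Between two boxes the solution follows the separatrix for a bounded time. Along the separatrix, $\int(dF-d_xW)\,ds=dS$. Hence $\int(-dF\cdot Y)\,ds=-S'$, up to errors that vanish with $\rho$ and $h_*$. This gives (a) and (c). ∎

### A.3 Encounters and escape

**Proof of lemma 7.** Let $T_3(\vartheta)$ and $T_2$ be the periods. Let $t_3(\vartheta)$ and $t_2(\vartheta)$ be the short signed travel times from $X$ to $X'$ along the two conics.

The function $T_3$ is even. The function $t_3-t_2$ has a simple zero at $\vartheta=0$, because the speeds differ. So no function $kT_3+t_3-t_2$ with $k\ge0$ is constant. (If the orbit at $\vartheta=0$ is parabolic, this function is unbounded for $k\ge1$.)

On a small interval away from $0$, use $x=T_3/T_2$ as coordinate and put $f=(t_3-t_2)/T_2$, with $|f'|\le C$. A collision at $X'$ after $k$ revolutions means $kx+f(x)\in\mathbb Z$. A collision at $X$ means $kx\in\mathbb Z$.

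Take a reduced fraction $p/n$ in the middle of the interval, with $n$ large. Choose it outside the finite set where $kx+f\in\mathbb Z$ for some $k\le2C+2$. Pick $0\le k<n$ such that $kp/n+f(p/n)$ is within $1/(2n)$ of an integer. If $k\le2C+2$, replace $k$ by $k+n$.

The derivative of $kx+f$ exceeds $k/2$. So $kx+f\in\mathbb Z$ has a simple root with $|x-p/n|<1/(nk)$. If $x=p/n$, then $k<n$. Otherwise $x$ is not a fraction with denominator at most $k$. In both cases $jx\notin\mathbb Z$ for $1\le j\le k$, which excludes an earlier collision at either point. ∎

**Proof of lemma 8.** With $m'=m_2+m_3$, we have $\ddot\xi=-m'\xi/|\xi|^3+O(1)$. Let $u^-$ be the incoming velocity, and start a small time $t_0$ before the collision.

As long as $\xi\cdot u^-\le-Km'$, the velocity changes by $O(t_0+1/K)$. So every solution of the path reaches the line $\xi\cdot u^-=-Km'$ transversally. On this line $j=(\xi\wedge\dot\xi)/m'$ is continuous along the path, and tends to opposite infinities at its ends.

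Choose a subpath on which $j$ runs over a given compact interval not containing $0$. In the variables $\xi/m'$ and $t/m'$ the motions converge to Kepler hyperbolas, with deflection $2\arctan\big(1/(|u^-|j)\big)$. After the passage, the velocity again changes by $O(t_0+1/K)$. Take $K$ large and $t_0$ small. ∎

**Proof of lemma 9.** Shift time so that the given instant is $t_1=R/V$. For a set $\mathcal S$ of bodies let $m_{\mathcal S}$ be its mass, and put
$$\Phi(m)=\frac1{16}\sum_{\mathcal S}(m-m_{\mathcal S})_+ .$$
The slope of $\Phi$ lies in $[0,1]$, and jumps by at least $1/16$ at each $m_{\mathcal S}$. For $u_k=3^{-k}V/4$, $0\le k\le16$, define
$$F_k(t)=\max_{\mathcal S}\Big[\sum_{i\in\mathcal S}m_i(w_i-2u_kt)+u_kt\,\Phi(m_{\mathcal S})\Big].$$
Let $\mathcal S$ be a maximizer. Comparing it with the sets obtained by adding or removing one body gives
$$w_i\ge u_kt,\qquad w_i-w_j\ge u_kt/16\qquad(i\in\mathcal S,\ j\notin\mathcal S).$$
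Internal forces cancel. So, with $A=512/u_{16}^2$, we have $F_k''\ge-Am_{\mathcal S}/t^2$ in the sense of distributions.

Take $\epsilon_0=3^{-16}/4$. Near $t_1$ the only maximizer is $\{3\}$, and $tF_k'-F_k=0$ at $t_1$.

Fix a time $t_2>t_1$ at which the solution exists. Let $M_k>0$ be the largest mass of a maximizer of $F_k$ on $[t_1,t_2]$. Only fifteen positive values are possible, so $M_{k+1}\le M_k$ for some $k$. At a time when $M_k$ is attained, we have $F_{k+1}/t\ge M_ku_{k+1}$.

On the other hand, integrating the inequality for $F_{k+1}''$ gives
$$(F_{k+1}/t)'\ge-AM_k\log(t/t_1)/t^2 .$$
Hence $F_{k+1}/t$ decreases by at most $AM_k/t_1$ in all. The hypothesis on $R$ gives $A/t_1<u_{16}$, so $F_{k+1}(t_2)>0$. A maximizer at $t_2$ is therefore nonempty, and some $w_i(t_2)\ge u_{16}t_2=\epsilon_0Vt_2$. ∎
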